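\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dK}{d_{\mathrm{K}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Optimal bounds for the chi-square approximation of permutation statistics and tests of independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pearson's statistic for independence, the Kruskal--Wallis statistic and the usual kernel test statistics are squared norms of vector-valued permutation statistics. We bound the Kolmogorov distance between any such squared norm and its Gaussian counterpart. The bound has the optimal order $n^{-1}$, needs only fourth moments, and has a constant that does not depend on the dimension. The only assumption is that the covariance has at least five non-negligible eigenvalues, and five cannot be replaced by four. For a two-way table of any size, with any margins and at least five degrees of freedom, the error in the chi-square approximation of Pearson's statistic is therefore at most an absolute constant divided by the harmonic mean of the expected counts. We deduce conditions for the validity of the other power divergence tests. For independent sums and centred balls in Hilbert space, our result lowers the number of eigenvalues in the Bentkus--G\"otze theorem from nine to five.
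\end{abstract}

\noindent{\bf AMS 2010 Subject Classification:} Primary 60F05; 62E17; 62H17

\section{Introduction}

Suppose that $n$ individuals are cross-classified in an $I\times J$ table, $I,J\geq2$, with cell counts $U_{ij}$, non-zero row totals $np_i$ and non-zero column totals $nq_j$. The expected counts are $e_{ij}=np_iq_j$. Independence of the two classifications is tested with one of the power divergence statistics of Cressie and Read \cite{cr84},
\[
T_\lambda=\frac{2}{\lambda(\lambda+1)}\sum_{i,j}U_{ij}\bigg[\bigg(\frac{U_{ij}}{e_{ij}}\bigg)^\lambda-1\bigg].
\]
The most common choices are Pearson's statistic $X^2=T_1=\sum_{i,j}(U_{ij}-e_{ij})^2/e_{ij}$ and the likelihood ratio statistic $T_0$, defined by continuity. We work under the null hypothesis and conditionally on the margins. The table then arises by matching the $n$ row labels to the $n$ column labels with a uniform random permutation. The statistic is referred to the $\chi^2_{(\nu)}$ distribution, $\nu=(I-1)(J-1)$, and the adequacy of this approximation is usually judged by rules of thumb on the expected counts, such as those of Cochran \cite{co54}.

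Much is known when the cell probabilities are specified in advance. For a multinomial sample over $r$ cells, Gaunt, Pickett and Reinert \cite{gpr17} used Stein's method to get a bound of order $n^{-1}$ for Pearson's statistic and smooth test functions. Gaunt \cite{g22} extended this to all $\lambda>-1$, and asked about the correct dependence on the number of cells and about the role of the index $\lambda=2/3$. In the Kolmogorov distance $\dK(X,Y)=\sup_x|\PP(X\leq x)-\PP(Y\leq x)|$, which controls the level of a test, the rate $n^{-1}$ holds for Pearson's statistic with fixed $r\geq6$ \cite{gu03}.

The last result belongs to the theory of $|W|^2$, where $W$ is a normalised sum of $n$ i.i.d.\ vectors in $\R^d$. Esseen \cite{e45} obtained the rate $n^{-d/(d+1)}$. Bentkus and G\"otze reached $n^{-1}$ for $d\geq5$ under an independence assumption on five coordinates \cite{bg96}, and in general for $9\leq d\leq\infty$ \cite{bg97}. G\"otze and Zaitsev \cite{gz14} proved the rate $n^{-1}$ for all finite $d\geq5$, with a constant that depends on $d$ and on all eigenvalues of the covariance. The general bounds of this order in Hilbert space that are surveyed in \cite{pu13} involve at least nine eigenvalues. Dependence on the dimension is the subject of much recent work on independent sums: see \cite{fk24,nssu} for centred balls, \cite{z2} for ellipsoids and \cite{ling,z1} for convex sets.

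These theorems do not apply to a statistic built from one random permutation. For such statistics the multivariate combinatorial central limit theorem gives the rate $n^{-1/2}$, with constants that grow with the dimension \cite{bog93,fr15}. To our knowledge, the rate $n^{-1}$ in Kolmogorov distance has not been established for Pearson's test of independence or for the Kruskal--Wallis test, even with fixed degrees of freedom.

In this paper, we prove a bound of order $n^{-1}$ for the squared norm of an arbitrary vector-valued, possibly stratified, permutation statistic (Theorem \ref{thm1}). For contingency tables with $\nu\geq5$ it gives
\begin{equation}\label{intro}
\dK(X^2,\chi^2_{(\nu)})\leq\frac{C}{H},\qquad H=IJ\bigg(\sum_{i,j}\frac1{e_{ij}}\bigg)^{-1},
\end{equation}
with an absolute constant $C$. Thus the harmonic mean $H$ of the expected counts controls the error, whatever the size and shape of the table. The theorem also applies to rank tests, to the randomisation distribution in the analysis of variance and to kernel tests. It needs only five eigenvalues of the covariance, in any dimension. We are not aware of an earlier general result with this property, even for i.i.d.\ summands.

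Section \ref{sec2} contains the results, followed by remarks on the method, on optimality and on the choice of $\lambda$. The lemmas are collected in Section \ref{sec3}, and the results are proved in Section \ref{sec4}. Appendix \ref{appa} recalls a theorem from the geometry of numbers and derives from it an estimate used in Section \ref{sec3}.

\section{Main results}\label{sec2}

Partition $\{1,\ldots,n\}$ into strata of size at least two; there may be just one stratum. Write $i\sim j$ if $i$ and $j$ lie in the same stratum, and let $n_i$ be the size of the stratum containing $i$. Let $\pi$ be uniform among the permutations that map each stratum to itself. Given vectors $a(i,j)\in\R^d$ for $i\sim j$, put
\[
W=\sum_{i=1}^n\big\{a(i,\pi(i))-\E a(i,\pi(i))\big\}.
\]
Let $\Sigma\neq0$ be the covariance matrix of $W$, with eigenvalues $\sigma_1\geq\sigma_2\geq\cdots$, and let $G\sim N(0,\Sigma)$. Define
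\[
\Lambda_s=\sum_{j\geq s}\sigma_j^2,\qquad L=\frac1{\Lambda_1}\sum_{i=1}^n\E|a(i,\pi(i))|^4.
\]

\begin{theorem}\label{thm1}
Let $\rho>0$. If $\Lambda_5\geq\rho\Lambda_1$, then
\begin{equation}\label{main}
\dK(|W|^2,|G|^2)\leq C_\rho L,
\end{equation}
where $C_\rho$ depends only on $\rho$. If $\Lambda_4\geq\rho\Lambda_1$, then $\dK(|W|^2,|G|^2)\leq C_{\rho,\varepsilon}L^{1-\varepsilon}$ for every $\varepsilon\in(0,1)$.
\end{theorem}

If $\Sigma$ is an orthogonal projection of rank $\nu\geq5$, then $|G|^2\sim\chi^2_{(\nu)}$, $\Lambda_1=\nu$, and we may take $\rho=1/5$. The constant in (\ref{main}) is then absolute.

Many statistics have the form treated in the next corollary. Taking $A$ and $B$ to be centred Gram matrices gives, for example, the squared sample distance covariance \cite{srb07} and the squared empirical maximum mean discrepancy \cite{gr12}.

\begin{corollary}\label{corgram}
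Let $A,B$ be non-zero positive semi-definite $n\times n$ matrices with zero row sums and eigenvalues $(\alpha_i)$, $(\beta_j)$. Let $Q=\sum_{k,l}A_{kl}B_{\pi(k)\pi(l)}$, with $\pi$ a uniform permutation. Suppose that the four largest of the numbers $\alpha_i^2\beta_j^2$ make up at most a proportion $1-\rho$ of their total. Then, for independent standard normal $Z_{ij}$,
\[
\dK\bigg((n-1)Q,\ \sum_{i,j}\alpha_i\beta_jZ_{ij}^2\bigg)\leq\frac{C_\rho}{n}\cdot\frac{n^{-1}\sum_kA_{kk}^2}{n^{-2}\sum_{k,l}A_{kl}^2}\cdot\frac{n^{-1}\sum_kB_{kk}^2}{n^{-2}\sum_{k,l}B_{kl}^2}.
\]
\end{corollary}

\begin{corollary}\label{cortable}
The bound (\ref{intro}) holds for all tables with $\nu\geq5$. If $\nu=4$, then $\dK(X^2,\chi^2_{(4)})\leq C_\varepsilon H^{-1+\varepsilon}$ for every $\varepsilon\in(0,1)$.
\end{corollary}

\begin{corollary}\label{corkw}
Allocate $n$ real numbers, not all equal and with kurtosis $\kappa$, at random to $I\geq6$ groups of sizes $m_1,\ldots,m_I$. Let $\mathrm{SSB}$ and $\mathrm{SST}$ be the between-group and total sums of squares. Then, for an absolute constant $C$,
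\[
\dK\bigg((n-1)\frac{\mathrm{SSB}}{\mathrm{SST}},\ \chi^2_{(I-1)}\bigg)\leq\frac{C\kappa}{I}\sum_{i=1}^I\frac1{m_i}.
\]
For the numbers $1,\ldots,n$ this is the Kruskal--Wallis statistic, and $\kappa\leq9/5$.
\end{corollary}

For the other power divergence statistics, put $A_p=\sum_i(1-p_i)(1-2p_i)/p_i$ and $B_p=\sum_i(1-p_i)^2/p_i$, and define $A_q,B_q$ in the same way.

\begin{corollary}\label{corpd}
Let $\lambda>-1$, $\nu\geq5$ and $\min_{i,j}e_{ij}\geq1$. Put $b_\lambda=\E[T_\lambda-X^2]$. Then
\[
\dK(T_\lambda-b_\lambda,\chi^2_{(\nu)})\leq C_\lambda H^{-1/3},
\]
and
\begin{equation}\label{bias}
\bigg|b_\lambda-\frac{\lambda-1}{12n}\big\{4A_pA_q+3(\lambda-2)B_pB_q\big\}\bigg|\leq C_\lambda\sum_{i,j}\frac1{e_{ij}^2}.
\end{equation}
\end{corollary}

Because strata are allowed, Theorem \ref{thm1} also covers independent sums.

\begin{corollary}\label{corind}
Let $W$ be the sum of independent centred random elements $\xi_1,\ldots,\xi_n$ of a real separable Hilbert space, with finite fourth moments. Then Theorem \ref{thm1} holds with $L=\sum_i\E|\xi_i|^4/\Lambda_1$.
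\end{corollary}

\begin{remark}[On the proof]
We compare characteristic functions. At high frequencies we follow the route of \cite{bg97,gz14}: G\"otze's symmetrisation \cite{go79}, reduction to a theta series, and the G\"otze--Margulis averaging theorem \cite{bghm}. Random swaps supply the independent signs that this needs. That device is classical, and is used for convex sets in \cite{z1}. At low frequencies we use Stein's method in the manner of Tikhomirov \cite{t80}, with couplings of the kind in \cite{b84,go05}. As in \cite{g22,gpr17}, the term of order $n^{-1/2}$ is removed by parity.

The main new step is Lemma \ref{lemosc}. Each derivative of $\ee^{\ii t|w|^2}$ produces a factor $t\ip wx$, which would ordinarily cost a factor $t$. The lemma shows that inside the expectation it costs only $\sqrt t$, whatever the spectrum of $\Sigma$. The fourth-order errors are therefore of size $Lt^2$, and the decay $t^{-5/2}$ given by five eigenvalues is enough.
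\end{remark}

\begin{remark}[Optimality]
Take a table in which all expected counts equal an integer $H$. Then $HX^2$ is an integer, so $\dK(X^2,\chi^2_{(\nu)})\geq c_\nu/H$. Hence the order $n^{-1}$ cannot be improved for any $I,J$.

Nor can the constant in (\ref{intro}) be made to tend to zero as $\nu\to\infty$. If $I=2$ in this example, the $U_{1j}$ are i.i.d.\ $\mathrm{Bin}(2H,1/2)$ variables conditioned on their sum, and $X^2=\sum_j2(U_{1j}-H)^2/H$. Before conditioning, each term has mean $1$ and variance $2-1/H$, and is uncorrelated with $U_{1j}$. The conditional central limit theorem \cite{h79} gives $(X^2-J)/\sqrt J\rightarrow_dN(0,2-1/H)$ as $J\to\infty$. The limiting Kolmogorov error is thus at least $c/H$.

Finally, (\ref{main}) fails with four eigenvalues, for a well-known reason. Let $W\in\R^4$ have independent coordinates, each a normalised sum of $2k$ random signs, with $k$ odd. This is a permutation statistic with strata of size two and $L\asymp1/k$. By the four-square theorem, $\PP(|W|^2=2)\geq ck^{-2}\sum_{m\mid k}m$, which is not $O(1/k)$.
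\end{remark}

\begin{remark}[Conditions for convergence and the choice of index]
Fix $\lambda>-1$ and consider tables with $\nu\geq5$ and $\min_{i,j}e_{ij}\to\infty$. By Corollary \ref{corpd}, $\dK(T_\lambda,\chi^2_{(\nu)})\to0$ if and only if $b_\lambda/\sqrt\nu\to0$. By (\ref{bias}), it suffices that $H/\sqrt\nu\to\infty$. For $\lambda=0$ the main term in (\ref{bias}) equals
\[
\frac1{6n}\Big(\sum_ip_i^{-1}-1\Big)\Big(\sum_jq_j^{-1}-1\Big)-\frac\nu n,
\]
in agreement with Williams' correction \cite{w76}. For the likelihood ratio statistic, the condition $H/\sqrt\nu\to\infty$ is therefore also necessary.

For square tables with equal margins and $I\to\infty$,
\[
b_\lambda=\frac{(\lambda-1)(3\lambda-2)}{12}\frac\nu H+O\bigg(\frac{\sqrt\nu}H+\frac\nu{H^2}\bigg).
\]
So $H/\nu^{1/4}\to\infty$ suffices for $\lambda=2/3$, whereas $H/\nu^{1/2}\to\infty$ is needed for $\lambda\notin\{2/3,1\}$. This answers the analogue for tables of the question in \cite{g22} about $\lambda=2/3$. The special index depends on the margins, however. For two rows with equal totals, $A_p=0$ and the special index is $2$.
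\end{remark}

\begin{remark}[Limitations]
We have not computed numerical constants, so (\ref{intro}) does not certify a particular threshold such as five expected observations per cell. We do not claim that the exponent $1/3$ in Corollary \ref{corpd} is optimal, and we do not treat $\nu\leq3$.
\end{remark}

\section{Preliminary lemmas}\label{sec3}

We extend $\ip\cdot\cdot$ bilinearly to $\mathbb C^d$, write $|\cdot|$ for the Hermitian norm, and put $\partial_x=\ip x\nabla$. The operator and Hilbert--Schmidt norms of a matrix are $\|\cdot\|$ and $\|\cdot\|_{\rm HS}$.

An array is \emph{centred} if its row and column sums vanish in every stratum. Let $\bar a$ be obtained from $a$ by subtracting the row and column means and adding the overall mean, stratum by stratum. The map $a\mapsto\bar a$ is the orthogonal projection onto centred arrays. It leaves $W$ unchanged, multiplies $\max|a(i,j)|$ by at most $4$, and multiplies $\sum_i\E|a(i,\pi(i))|^4$ by at most $256$. For any array put
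\[
\Sigma[a]=\sum_{i\sim j}\frac{a(i,j)a(i,j)^\intercal}{n_i-1}.
\]
If $a$ is centred, this is the covariance of $W$ \cite{h51}.

A \emph{pattern} $\omega$ is a set of pairs $(i,j)$, $i\sim j$, with distinct rows $i$ and distinct columns $j$. We identify $\pi$ with its graph and write $\E_\omega$ for expectation given $\omega\subset\pi$. The operator $\E_\omega$ acts on $\pi$ and $W$ only, with any auxiliary variables held fixed.

\begin{lemma}\label{lemsw}
Fix a pattern $\omega$, and let $\omega'$ consist of the pairs of $\pi$ that share a row or column with $\omega$, so that $|\omega'|\leq2|\omega|$. There is a vector $\Delta=\Delta(\omega,\omega')$, a signed sum of at most $4|\omega|$ entries $a(i,j)$ with $i$ a row and $j$ a column of $\omega'$, such that for all $f$,
\[
\E_\omega f(W)=\E f(W+\Delta)=\E[\E_{\omega'}f(W+\Delta)],\qquad \E f(W)=\E[\E_{\omega'}f(W)].
\]
\end{lemma}

\begin{proof}
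For each $(i,j)\in\omega$ in turn, exchange the value in row $i$ with the value $j$. Each step turns a permutation that is uniform subject to the earlier constraints into one that is uniform subject also to the new constraint. Only the rows and columns of $\omega'$ take part. Let $\Delta$ be the total change in $W$. Finally, for any possible value $\omega^*$ of $\omega'$, the events $\{\omega'=\omega^*\}$ and $\{\omega^*\subset\pi\}$ coincide.
\end{proof}

A \emph{quad} is a pattern $\{(i,j),(k,l)\}$ within one stratum, and its \emph{increment} is
\[
D=a(i,l)+a(k,j)-a(i,j)-a(k,l).
\]
Consider a stratum of size $N$ whose contribution to $W$ is $W_*$. Let $\omega_0$ consist of two pairs of $\pi$ chosen at random in this stratum. Then $\omega_0$ is a uniform quad, $(W,W+D)$ is exchangeable, and $\E[D\mid\pi]=-2(W_*-\E W_*)/(N-1)$. Therefore
\begin{equation}\label{pair}
\E[(W_*-\E W_*)f(W)]=\frac{N-1}4\,\E\big[D\,\E_{\omega_0}\{f(W+D)-f(W)\}\big].
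\end{equation}
In particular,
\begin{equation}\label{covq}
\mathrm{Cov}(W_*)=\frac{N-1}4\,\E[DD^\intercal].
\end{equation}

\begin{lemma}\label{lemstein}
Let $a$ be centred, with $\max|a(i,j)|\leq4$, $\sum_i\E|a(i,\pi(i))|^4\leq\ell$ and $\mathrm{Cov}(W)=S$. Let $|\omega|\leq q$, and let $m_\omega,S_\omega$ be the mean and covariance of $W$ given $\omega\subset\pi$. Then
\begin{equation}\label{condcov}
|m_\omega|\leq16q,\qquad\|S_\omega-S\|\leq C_q\sqrt\ell.
\end{equation}
There is a finite measure, with integral $\bE$, on vectors $D,Y_1,Y_2$, numbers $\zeta_1,\zeta_2\in[0,1]$ and patterns $\omega_1,\omega_2$ of size at most $q+8$, such that for smooth $f$,
\begin{align}
&\E_\omega[(W-m_\omega)f(W)-S_\omega\nabla f(W)]=\bE\big[D\,\E_{\omega_1}\partial_D\partial_{Y_1}f(W+\zeta_1Y_1)\big]\label{exp1}\\
&\qquad=\bE\big[D\,\E_\omega\partial_D\partial_{Y_1}f(W)\big]+\bE\big[D\,\E_{\omega_2}\partial_D\partial_{Y_1}\partial_{Y_2}f(W+\zeta_2Y_2)\big].\label{exp2}
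\end{align}
For $Y\in\{D,Y_1,Y_2\}$ and every complex matrix $A$ with $d$ columns,
\begin{equation}\label{local}
|Y|\leq112,\qquad\bE|Y|^4\leq C_q\ell,\qquad\bE|AY|^2\leq C_q\tr(ASA^*).
\end{equation}
\end{lemma}

\begin{proof}
First let $\omega=\emptyset$. In a stratum of size $N$, take a uniform quad $\omega_0$ with increment $Y_0=D$, and independent uniform variables $\zeta_0,\zeta_1,\zeta_2$ on $[0,1]$. For $j=0,1$, apply Lemma \ref{lemsw} to $\omega_j$ with a fresh copy of $\pi$. Call the resulting pattern and vector $\omega_{j+1}$ and $\Delta_{j+1}$, and put $Y_{j+1}=\zeta_jY_j+\Delta_{j+1}$. By that lemma and the fundamental theorem of calculus,
\[
\E_{\omega_j}g(W+\zeta_jY_j)=\E_\emptyset g(W)+\E'\big[\E_{\omega_{j+1}}\partial_{Y_{j+1}}g(W+\zeta_{j+1}Y_{j+1})\big].
\]
Here $\E'$ averages over $(\omega_{j+1},\zeta_{j+1})$, and $g$ may depend on the earlier choices. Let $\bE$ be the sum over strata of $(N-1)/4$ times the expectation over all these choices. In (\ref{pair}), write $f(W+D)-f(W)$ as the $\zeta_0$-average of $\partial_Df(W+\zeta_0D)$. The last display with $j=0$ and $g=\partial_Df$, together with (\ref{covq}), gives (\ref{exp1}). Using it again with $j=1$ and $g=\partial_D\partial_{Y_1}f$ gives (\ref{exp2}).

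Each of $D,Y_1,Y_2$ is a combination, with coefficients in $[-1,1]$, of at most $28$ entries from the rectangle formed by the rows and columns of $\omega_2$. This rectangle has at most $64$ cells. Its law is invariant under separate relabellings of rows and columns, so it contains any given cell with probability at most $64/N^2$. Thus $\bE|AY|^p\leq C\sum_{i\sim j}n_i^{-1}|Aa(i,j)|^p$ for $p=2,4$, and (\ref{local}) follows.

For general $\omega$, carry out the same construction on the rows and columns not used by $\omega$, and adjoin $\omega$ to $\omega_1$ and $\omega_2$. Strata with fewer than two remaining rows are ignored. The identity (\ref{pair}) does not require a centred array, and the reduced sizes satisfy $N'\geq N/(q+1)$. Hence (\ref{exp1})--(\ref{local}) still hold.

The bound on $m_\omega$ follows from Lemma \ref{lemsw}. Let $\bE_0$ denote $\bE$ for the empty pattern. It gives each quad the mass $1/\{2N^2(N-1)\}$. By (\ref{covq}), $S_\omega-S=\bE_0[\gamma DD^\intercal]$, where $\gamma=0$ in strata not met by $\omega$, $\gamma=-1$ on quads sharing a row or column with $\omega$, and $0\leq\gamma\leq C_q/N$ on the other quads. Thus $\bE_0\gamma^2\leq C_q$, and the Cauchy--Schwarz inequality completes the proof of (\ref{condcov}).
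\end{proof}

\begin{lemma}\label{lemmom}
In the setting of Lemma \ref{lemstein}, let $b\in\R^d$ with $|b|\leq q$. For $x\in\mathbb C^d$ and $p\geq1$,
\[
\big(\E_\omega|\ip{W+b}x|^p\big)^{1/p}\leq C_{p,q}\big(|x|+|S^{1/2}x|\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemsw} we may take $\omega=\emptyset$ and $b=0$. We may also take $x$ real and $p$ even. Apply (\ref{pair}) to $f(w)=\ip wx^{p-1}$, sum over strata, and use Lemma \ref{lemsw} and (\ref{covq}). This gives
\[
\E\ip Wx^p\leq(p-1)|S^{1/2}x|^2\,\E\big(|\ip Wx|+48|x|\big)^{p-2},
\]
and the result follows by induction on $p$.
\end{proof}

The next lemma is the arithmetic input. It is a version of an estimate in \cite{gz14}, and is proved in Appendix \ref{appa}.

\begin{lemma}\label{lemtheta}
Let $s\in\{4,5\}$ and $A,M\geq1$, and let $B$ be a real $s\times s$ matrix with $\|B\|,\|B^{-1}\|\leq A$. Let the coordinates of $K,K'\in\mathbb Z^s$ be i.i.d.\ with characteristic function $\exp\{-M(1-\cos x)\}$. Put $\theta_B(u)=\E\exp(\ii u\ip{K}{BK'})\geq0$. Then
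\[
\theta_B(u)\leq C_A(1+Mu)^{-s},\qquad0\leq u\leq AM^{-1/2}.
\]
If $\beta\geq1/2$ and $\beta s>2$, then also
\[
\int_{M^{-1/2}/A}^A\theta_B(u)^{1/2}\,\frac{\dd u}u\leq C_{A,\beta}M^{-1/(2\beta)}.
\]
\end{lemma}

For the rest of this section, fix $s\in\{4,5\}$, $\varepsilon\in(0,1/10]$ and $L\in(0,1)$, and a covariance matrix $\Sigma$ with $\Lambda_1=1$ and $\Lambda_s\geq\rho$. If $s=5$ we take $\varepsilon=1/10$. Put
\[
\varkappa(t)=(1+t)^{-s/2},\qquad T=L^{-1/2+\varepsilon},\qquad L_*=T^{-s/2}=\begin{cases}L,&s=5,\\L^{1-2\varepsilon},&s=4.\end{cases}
\]
Constants $c,C$ may depend on $\rho$, $\varepsilon$ and the integers $k,q$ below, but on nothing else. Note that $L^2\leq C\varkappa(t)$ for $t\leq L^{-1/2}$. Writing $\wedge^s$ for the exterior power, we also have
\begin{equation}\label{wedge}
s!\,\tr\big[(\wedge^s\Sigma)^2\big]=\sum_{j_1,\ldots,j_s\ \mathrm{distinct}}\sigma_{j_1}^2\cdots\sigma_{j_s}^2\geq\Lambda_s^s\geq\rho^s.
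\end{equation}
Call a centred array \emph{admissible} if $\sum_i\E|a(i,\pi(i))|^4\leq256L$ and $\Sigma-\Sigma[a]$ is positive semi-definite with trace at most $4\sqrt L$.

\begin{lemma}\label{lemdecay}
Let $a$ be admissible. For $|\omega|\leq q$, all $b\in\R^d$ and $0\leq t\leq L^{-1/2}$,
\begin{equation}\label{decay}
\big|\E_\omega\ee^{\ii t|W+b|^2}\big|\leq C\varkappa(t).
\end{equation}
Moreover,
\begin{equation}\label{high}
\int_{L^{-1/2}}^{1/L}\big|\E\ee^{\ii t|W|^2}\big|\,\frac{\dd t}t\leq CL_*.
\end{equation}
\end{lemma}

\begin{proof}
Both claims are trivial if $L$ is bounded below, so we assume that $L$ is sufficiently small.

\emph{Step 1: independent signs.} In each stratum, of size $N$ say, choose $m=\lceil N/4\rceil$ quads in succession, each uniformly among those sharing no row or column with the earlier ones. Match the other rows and columns uniformly. Give each chosen quad $p$ an independent random sign $\eta_p$, and exchange its two columns if $\eta_p=-1$. The result is a uniform permutation $\pi$. If $-2v_p$ is the increment of the quad $p$, then $W-\sum_p\eta_pv_p$ does not depend on the signs.

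Independently, give each chosen quad colour $1$ or colour $2$, each with probability $(N-1)/(8m)\leq1/2$, and otherwise no colour. Let $h=C_0L$, and remove the colour if $|v_p|^2>h$. Let $V_r$ be the sum of $v_pv_p^\intercal$ over the quads of colour $r$ in all strata. Since $\sum_p\E|v_p|^4\leq CL$, (\ref{covq}) gives $\|\E V_r-\Sigma[a]/8\|_{\rm HS}\leq C/C_0$, with $C$ absolute. We claim that
\begin{equation}\label{conc}
\E\|V_r-\E V_r\|_{\rm HS}^4\leq CL^2.
\end{equation}

Reveal the quads and their colours one at a time. Within a stratum, let $F_p$ be the contribution of the $p$th quad to $V_r$. Let $\Omega_p$ be the set of quads still available after $p$ choices, and let $M_p$ be the mean contribution of a uniform element of $\Omega_p$. The Doob martingale of $V_r$ has increments
\[
F_p-M_{p-1}+(m-p)(M_p-M_{p-1}),
\]
where the last term is absent if $p=m$. For $p<m$ we have $|\Omega_p|\geq cN^4$ and $|\Omega_{p-1}\setminus\Omega_p|\leq CN^3$. Also,
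\[
M_p-M_{p-1}=\frac{|\Omega_{p-1}\setminus\Omega_p|}{|\Omega_p|}(M_{p-1}-M_p'),
\]
where $M_p'$ is the mean contribution over $\Omega_{p-1}\setminus\Omega_p$. Given the first $p-1$ choices, a uniform element of this random set is uniform on $\Omega_{p-1}$, by symmetry. By Jensen's inequality and $|\Omega_{p-1}|\geq c|\Omega_0|$, each martingale increment therefore has conditional second moment at most $C\E|v_p|^4$. Its norm is at most $Ch$. The Burkholder--Rosenthal inequality in Hilbert space \cite{p94} now gives (\ref{conc}).

Represent the conditional law of $W$ by $W+\Delta$, as in Lemma \ref{lemsw}. At most $2q$ of the chosen quads share a row or column with $\omega$, and $\Delta$ does not depend on the signs of the others. Remove the colours of these quads, which changes $V_r$ by at most $2qh$ in norm. Condition on everything except the signs of the coloured quads. Then
\[
W+\Delta+b=b'+X_1+X_2,\qquad X_r=\sum_{p\text{ of colour }r}\eta_pv_p,
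\]
with $b'$ fixed. Given $c_0\in(0,1/2)$, we can choose $C_0$ so that, outside an event of probability at most $CL^2$,
\[
\|V_r-\Sigma/8\|_{\rm HS}\leq c_0,\qquad r=1,2.
\]
As $\wedge^sV$ is a restriction of $V^{\otimes s}$, the map $V\mapsto\wedge^sV$ is $s$-Lipschitz on the Hilbert--Schmidt unit ball. By (\ref{wedge}), a suitable choice of $c_0=c_0(\rho)$ ensures that
\begin{equation}\label{good}
\|V_r\|_{\rm HS}\leq1,\qquad\tr[(\wedge^sV_1)(\wedge^sV_2)]\geq c.
\end{equation}
Steps 2--4 are carried out under this conditioning, assuming (\ref{good}).

\emph{Step 2: symmetrisation.} Put $\Psi_r(x)=\frac14\sum_{p\text{ of colour }r}(1-\cos\ip x{v_p})$. Let $Z_1,Z_2$ be independent compound Poisson vectors with characteristic functions $\ee^{-\Psi_1},\ee^{-\Psi_2}$, and let $X_1'$ be an independent copy of $X_1$. By the Cauchy--Schwarz inequality and two uses of $|\cos x|\leq\exp\{-(1-\cos2x)/4\}$,
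\begin{align}
\big|\E\ee^{\ii t|b'+X_1+X_2|^2}\big|^2&\leq\E\prod_{p\text{ of colour }2}|\cos(2t\ip{X_1-X_1'}{v_p})|\leq\E\ee^{4\ii t\ip{X_1-X_1'}{Z_2}}\nonumber\\
&=\E\prod_{p\text{ of colour }1}\cos^2(4t\ip{v_p}{Z_2})\leq\E\ee^{-\Psi_1(8tZ_2)}.\label{weyl}
\end{align}

\emph{Step 3: a well-conditioned matrix.} Let $z_1,\ldots,z_s$ have characteristic function $\ee^{-h\Psi_1}$, and let $z_1',\ldots,z_s'$ have characteristic function $\ee^{-h\Psi_2}$, all independently. Put $B=h^{-1}(\ip{z_i}{z_j'})_{i,j\leq s}$. The second moment matrix of $z_1\wedge\cdots\wedge z_s$ is $s!\wedge^s(hV_1/4)$, so
\[
\E(\det B)^2=16^{-s}(s!)^2\tr[(\wedge^sV_1)(\wedge^sV_2)]\geq c.
\]
Next we bound the moment of order $g=4s$ of an entry. Rosenthal's inequality gives
\[
\E|\ip{z_1}{z_1'}|^g\leq Ch^{g/2}\,\E|V_1^{1/2}z_1'|^g+Ch\sum_{p\text{ of colour }1}\E|\ip{v_p}{z_1'}|^g.
\]
Use the same inequality for $z_1'$, with $|v_p|^2\leq h$, $\|V_r\|\leq1$ and $\tr(V_1V_2)\leq1$. It yields
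\[
\E|V_1^{1/2}z_1'|^g\leq Ch^{g/2},\qquad\E|\ip{v_p}{z_1'}|^g\leq Ch^{g-1}\ip{v_p}{V_2v_p}.
\]
Hence $\E\|B\|^{4s}\leq C$. Since $|\det B|\leq\|B\|^s$ and $\|B^{-1}\|\leq\|B\|^{s-1}/|\det B|$, the Paley--Zygmund and Markov inequalities provide constants $A,c_1$ such that the event
\[
\mathcal E=\{\|B\|\leq A,\ \|B^{-1}\|\leq A\}
\]
has probability at least $2c_1$. Call $z=(z_1,\ldots,z_s)$ \emph{good} if $\PP(\mathcal E\mid z)\geq c_1$. Then $z$ is good with probability at least $c_1$.

\emph{Step 4: reduction to Lemma \ref{lemtheta}.} Put $M=c_1/(sh)\asymp1/L$. As $1-\ee^{-h\Psi_1}\leq h\Psi_1$,
\[
\Psi_1(x)\geq M\,\E\bigg[\sum_{i=1}^s(1-\cos\ip x{z_i})\ \bigg|\ z\text{ good}\bigg].
\]
Apply Jensen's inequality to bound $\ee^{-\Psi_1(x)/2}$, put $x=8tZ_2$, and take $L^2$ norms with respect to $Z_2$. By Minkowski's inequality,
\[
\big(\E\ee^{-\Psi_1(8tZ_2)}\big)^{1/2}\leq\E\Big[\big(\E_{K,Z_2}\ee^{8\ii t\ip{\sum_iK_iz_i}{Z_2}}\big)^{1/2}\ \Big|\ z\text{ good}\Big].
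\]
The inner expectation equals $\E_K\exp\{-\Psi_2(8t\sum_iK_iz_i)\}$. For each good $z$, repeat the argument for $\Psi_2$, this time conditioning $z_1',\ldots,z_s'$ on $\mathcal E$. Combining this with (\ref{weyl}) and removing the conditioning of Step 1, we obtain
\[
\big|\E_\omega\ee^{\ii t|W+b|^2}\big|\leq CL^2+\E\big[\theta_B(8ht)^{1/2}\big].
\]
Here $B$ is a random matrix with $\|B\|,\|B^{-1}\|\leq A$, whose law does not depend on $t$. Both claims follow from Lemma \ref{lemtheta}, after enlarging $A$. For (\ref{high}), take $\beta=1/2$ if $s=5$, and $1/(2\beta)=1-2\varepsilon$ if $s=4$.
\end{proof}

In the next lemma, a factor $\ip wx$ can typically be as large as $\sqrt u\,|x|$. The oscillation reduces its effective size to $|x|$.

\begin{lemma}\label{lemosc}
Let $0<u\leq T$, and let $a$ be admissible with $\max|a(i,j)|\leq4u^{-1/2}$. Let $|\omega|\leq q$ and $b\in\R^d$ with $|b|\leq q$, and put $w=\sqrt u\,W+b$. For all $k\geq0$ and $x_1,\ldots,x_k\in\mathbb C^d$,
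\begin{equation}\label{osc}
\bigg|\E_\omega\bigg[\ee^{\ii|w|^2}\prod_{j=1}^k\ip w{x_j}\bigg]\bigg|\leq C\varkappa(u)\prod_{j=1}^k|x_j|.
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemmas \ref{lemstein} and \ref{lemmom} to the array $\sqrt u\,a$. Thus $S=u\Sigma[a]$, $\|S\|\leq L^{-1/2}$ and $\ell=256Lu^2\leq256\delta^2$, where $\delta=L^\varepsilon$. Write $\Phi(w)=\ee^{\ii|w|^2}$ and $R=(\mathrm{Id}-2\ii S)^{-1}$.

Let $P$ be a polynomial, $x\in\mathbb C^d$ and $y=Rx$, so that $x=y-2\ii Sy$. Apply (\ref{exp1}) to $(P\Phi)(\cdot+b)$ and take the inner product with $y$. This gives
\begin{align}
\E_\omega[\ip wxP\Phi]&=\E_\omega\big[\big\{\ip{b+m_\omega}yP+\partial_{S_\omega y}P+2\ii\ip w{(S_\omega-S)y}P\big\}\Phi\big]\nonumber\\
&\quad+\bE\big[\ip Dy\,\E_{\omega_1}\partial_D\partial_{Y_1}(P\Phi)(w+\zeta_1Y_1)\big].\label{key}
\end{align}
We have $\|R\|\leq1$ and $\|SR\|\leq1/2$. So by (\ref{condcov}), (\ref{local}) and the Cauchy--Schwarz inequality,
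\begin{equation}\label{keyb}
|y|+|S_\omega y|\leq C|x|,\qquad\bE\big[|\ip Dy||D||Y_1|\big]\leq C\sqrt\ell\,|S^{1/2}Rx|.
\end{equation}

For $\tau\geq1$, define a norm by
\[
|x|_\tau=|g_\tau(S)x|,\qquad g_\tau(\sigma)=\min\{\tau,\max(1,\sqrt\sigma)\},
\]
so that $|x|\leq|x|_\tau\leq\tau|x|$. Let $\mu_\tau(k,q)$ be the supremum of the left-hand side of (\ref{osc}) over $|\omega|\leq q$, $|b|\leq q$ and products of at most $k$ factors with $|x_j|_\tau\leq1$. It is non-decreasing in $k$ and $q$. We must show that $\mu_1(k,q)\leq C\varkappa(u)$.

Call a vector \emph{high} if it lies in the span of the eigenvectors of $S$ with eigenvalue at least $\tau^2$, and \emph{low} if it lies in the span of the others. If $x$ is high and $|x|_\tau\leq1$, then
\begin{equation}\label{highx}
|x|\leq\tau^{-1},\qquad|S^{1/2}Rx|\leq\tau^{-2}.
\end{equation}
Suppose that $|x_j|_\tau\leq1$ for $j\leq k$ and that $x=x_1$ satisfies (\ref{highx}). Use (\ref{key}) with $P=\prod_{j\geq2}\ip w{x_j}$. The first two terms contribute at most $C\mu_\tau(k-1,q)$. The third contributes at most $C\delta\mu_\tau(k,q)$, because $|(S_\omega-S)y|_\tau\leq C\tau\delta|x|$. In the last term, $\partial_D\partial_{Y_1}(P\Phi)$ is $\Phi$ times a sum of boundedly many products of at most $k+1$ linear factors. Its expectation has modulus at most $C\tau^2|D||Y_1|\mu_\tau(k+1,q+112)$. By (\ref{keyb}) and (\ref{highx}), the left-hand side of (\ref{osc}) is therefore at most
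\begin{equation}\label{rec0}
C\mu_\tau(k-1,q)+C\delta\mu_\tau(k+1,q+112).
\end{equation}

For general $x_j$, split each one into its high and low parts and expand the product. A product with a high factor is bounded by (\ref{rec0}). A product of low factors is bounded by a constant, by H\"older's inequality and Lemma \ref{lemmom}, since $|x|+|S^{1/2}x|\leq2|x|_\tau$ for low $x$. As $\mu_\tau(0,q)\leq1$, induction on $k$ gives
\[
\mu_\tau(k,q)\leq C\{1+\delta\mu_\tau(k+1,q+112)\}.
\]
Iterate this $k$ times. With $\tau'=\tau\delta^{-1/2}$ we have $|x|_{\tau'}\leq\delta^{-1/2}|x|_\tau$, and so
\begin{equation}\label{rec1}
\mu_\tau(k,q)\leq C\{1+\delta^k\mu_\tau(2k,q+112k)\}\leq C\{1+\mu_{\tau'}(2k,q+112k)\}.
\end{equation}
Start from $\tau=1$ and apply (\ref{rec1}) $\lceil1/\varepsilon\rceil$ times. We reach a value with $\tau^2>\|S\|$, for which every vector is low and $\mu_\tau$ is bounded by a constant. Hence $\mu_1(k,q)\leq C$ for all $k$ and $q$.

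Finally, when $\tau=1$, (\ref{highx}) holds for every $x$ with $|x|\leq1$. So (\ref{rec0}) applies to all products, and induction on $k$ gives
\[
\mu_1(k,q)\leq C\{\mu_1(0,q)+\delta\mu_1(k+1,q+112)\}.
\]
Iterate this $m=\lceil2/\varepsilon\rceil$ times and use the bound just proved. We get $\mu_1(k,q)\leq C\{\mu_1(0,q+112m)+L^2\}$, which is at most $C\varkappa(u)$ by (\ref{decay}).
\end{proof}

\section{Proofs of main results}\label{sec4}

\noindent\emph{Proof of Theorem \ref{thm1}.} By centring and scaling, we may assume that $a$ is centred and $\Lambda_1=1$. We may also assume that $L$ is sufficiently small. In the notation introduced after Lemma \ref{lemtheta}, it is enough to prove that $\dK(|W|^2,|G|^2)\leq CL_*$.

Let $\phi$ and $\psi$ be the characteristic functions of $|W|^2$ and $|G|^2$. By (\ref{wedge}),
\begin{equation}\label{gauss}
|\psi(t)|=\prod_j(1+4t^2\sigma_j^2)^{-1/4}\leq C\varkappa(t),\qquad t\geq0.
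\end{equation}
In particular, the density of $|G|^2$ is bounded by $C$. We shall show that, with $\gamma=(s-4)/10$,
\begin{equation}\label{low}
|\phi(t)-\psi(t)|\leq CL\min(t^2,t^{-\gamma}),\qquad0<t\leq T.
\end{equation}
This suffices. Indeed, Esseen's smoothing inequality gives
\[
\dK(|W|^2,|G|^2)\leq C\int_0^{1/L}|\phi(t)-\psi(t)|\,\frac{\dd t}t+CL.
\]
By (\ref{low}), the range $t\leq T$ contributes at most $CL$ if $s=5$, and at most $CL\log(1/L)$ if $s=4$. By (\ref{decay}), (\ref{high}) and (\ref{gauss}), the remaining range contributes at most $CL_*$.

\emph{Step 1: truncation.} Fix $0<t\leq T$, and note that $Lt^2\leq L^{2\varepsilon}$. Call a pair $(i,j)$ \emph{large} if $t|a(i,j)|^2>1$. Write $a=a'+a''$, where $a''$ consists of the large entries. Let $\tilde a=\overline{a'}$, and mark the objects associated with $\tilde a$ by a tilde. Then $W':=\sum_ia'(i,\pi(i))=\tilde W+b_0$, where $b_0=-\sum_{i\sim j}a''(i,j)/n_i$. By the definition of $L$,
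\[
\sum_{(i,j)\text{ large}}\frac1{n_i}\leq Lt^2,\qquad\sqrt t\,|b_0|\leq Lt^2,\qquad\tr\Sigma[a'']\leq2Lt.
\]
Since centring is an orthogonal projection and $\tilde a=a-\overline{a''}$, we have
\[
\Sigma-\tilde\Sigma=2\Sigma[a'']-\Sigma[\overline{a''}],\qquad0\preceq\Sigma[\overline{a''}]\preceq\Sigma[a''].
\]
So $\Sigma-\tilde\Sigma$ is positive semi-definite with trace at most $4Lt$. Thus $\tilde a$ is admissible, and $\max|\tilde a(i,j)|\leq4t^{-1/2}$. We claim that
\begin{equation}\label{trunc}
|\phi(t)-\tilde\phi(t)|+|\psi(t)-\tilde\psi(t)|\leq CLt^2\varkappa(t).
\end{equation}

Differentiating $-\frac12\log\det(\mathrm{Id}-2\ii t\,\cdot\,)$ along the segment from $\Sigma$ to $\tilde\Sigma$ shows that $|\tilde\psi(t)/\psi(t)-1|\leq CLt^2$. With (\ref{gauss}), this bounds the second term in (\ref{trunc}). Differentiating in the shift and using Lemma \ref{lemosc} with $k=1$ gives
\[
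\big|\E\ee^{\ii t|W'|^2}-\tilde\phi(t)\big|\leq CLt^2\varkappa(t).
\]
It remains to compare $W$ with $W'$. For a pattern $\omega$ of large pairs, put
\[
F(\omega)=\exp\Big(\ii t\Big|W'+\sum_{(i,j)\in\omega}a(i,j)\Big|^2\Big),\qquad\hat F(\omega)=\sum_{\omega^*\subset\omega}(-1)^{|\omega\setminus\omega^*|}F(\omega^*).
\]
Let $\mathcal B$ be the set of large pairs of $\pi$. Then $\ee^{\ii t|W|^2}=F(\mathcal B)=\sum_{\omega\subset\mathcal B}\hat F(\omega)$. Restrict this sum to $|\omega|\leq m=\lceil1/\varepsilon\rceil$. The error vanishes if $|\mathcal B|\leq m$, and otherwise is at most
\[
1+2^m\sum_{j\leq m}\binom{|\mathcal B|}j\leq C\binom{|\mathcal B|}{m+1}.
\]
For any pattern, $\PP(\omega\subset\pi)\leq\ee^{|\omega|}\prod_{(i,j)\in\omega}n_i^{-1}$. Hence $\E\binom{|\mathcal B|}j\leq(\ee Lt^2)^j$. Also $|\E_\omega\hat F(\omega)|\leq C\varkappa(t)$ for $|\omega|\leq m$, by (\ref{decay}) applied to $\tilde a$. Therefore
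\[
\big|\phi(t)-\E\ee^{\ii t|W'|^2}\big|\leq CLt^2\varkappa(t)+C(Lt^2)^{m+1}\leq CLt^2\varkappa(t),
\]
which proves (\ref{trunc}).

\emph{Step 2: a differential equation.} Let $0<u\leq t$. Use the notation of the proof of Lemma \ref{lemosc} for the array $\tilde a$, with $\omega=\emptyset$ and $b=0$. Thus $w=\sqrt u\,\tilde W$, $S=u\tilde\Sigma$ and $\ell=256Lu^2$. Put
\[
\mathcal N(u)=\tr(S^2RR^*)=\sum_j\frac{u^2\tilde\sigma_j^2}{1+4u^2\tilde\sigma_j^2}.
\]
Direct differentiation gives
\begin{equation}\label{derivs}
u\tilde\phi'(u)=\ii\,\E[|w|^2\Phi],\qquad u\tilde\psi'(u)=\ii\tr(SR)\tilde\psi(u),\qquad u\frac{\dd}{\dd u}\log|\tilde\psi(u)|=-2\mathcal N(u).
\end{equation}
Apply the $j$th coordinate of (\ref{exp2}) to $f(w)=(Rw)_j\Phi(w)$, and sum over $j$. Since $R-2\ii SR=\mathrm{Id}$, we obtain, with $f_D(w)=\ip w{RD}\Phi(w)$,
\begin{equation}\label{ode}
\E\big[\{|w|^2-\tr(SR)\}\Phi\big]=\bE\,\E_\emptyset\partial_D\partial_{Y_1}f_D(w)+\bE\,\E_{\omega_2}\partial_D\partial_{Y_1}\partial_{Y_2}f_D(w+\zeta_2Y_2).
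\end{equation}
By Lemma \ref{lemosc} and (\ref{local}), the last term has modulus at most $C\varkappa(u)\bE[|D|^2|Y_1||Y_2|]\leq C\varkappa(u)\ell$.

In the other term, $\partial_D\partial_{Y_1}f_D$ is a linear combination, with absolute coefficients, of the odd functions
\[
\ip{y_1}{y_2}\ip w{y_3}\Phi\qquad\text{and}\qquad\ip w{y_1}\ip w{y_2}\ip w{y_3}\Phi,
\]
where $(y_1,y_2,y_3)$ is an ordering of $(RD,D,Y_1)$. In (\ref{key}) we now have $b+m_\omega=0$ and $S_\omega=S$. Taking $P=1$ and using (\ref{keyb}) and Lemma \ref{lemosc}, we get
\[
|\E[\ip wx\Phi]|\leq C\varkappa(u)\sqrt\ell\,|S^{1/2}Rx|.
\]
Next take $x=y_1$ and $P=\ip w{y_2}\ip w{y_3}$. Then $\partial_{Sy}P$ is a linear form, to which the last bound applies. Thus both odd functions have expectation of modulus at most
\[
C\varkappa(u)\sqrt\ell\,\sum_{j=1}^3|S^{1/2}Ry_j|\prod_{k\neq j}|y_k|.
\]
By (\ref{local}), $\bE|S^{1/2}Ry_j|^2\leq C\mathcal N(u)$ and $\bE\prod_{k\neq j}|y_k|^2\leq C\ell$. By the Cauchy--Schwarz inequality, (\ref{ode}) therefore has modulus at most $CLu^2\varkappa(u)\{1+\mathcal N(u)^{1/2}\}$. Integrating $(\tilde\phi/\tilde\psi)'$ with the help of (\ref{derivs}), we conclude that
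\begin{equation}\label{solve}
|\tilde\phi(t)-\tilde\psi(t)|\leq CL\int_0^tu\varkappa(u)\{1+\mathcal N(u)^{1/2}\}\exp\bigg(-2\int_u^t\frac{\mathcal N(v)}v\,\dd v\bigg)\dd u.
\end{equation}

\emph{Step 3: conclusion.} We have $1/2\leq\tr\tilde\Sigma^2\leq1$. Hence $\mathcal N(u)\leq u^2$ for all $u$, and $\mathcal N(u)\geq\mathcal N(1)\geq1/10$ for $u\geq1$. If $t\leq1$, then (\ref{solve}) is at most $CLt^2$. If $t>1$, the range $u\leq1$ contributes at most $CLt^{-1/5}$. For $1\leq u\leq t$, the integrand is at most
\[
Cu^{2-s/2}\Big(\frac ut\Big)^\gamma\cdot\frac{\mathcal N(u)}u\exp\bigg(-\int_u^t\frac{\mathcal N(v)}v\,\dd v\bigg).
\]
The first factor is at most $Ct^{-\gamma}$, and the second has integral at most $1$. Together with (\ref{trunc}), this proves (\ref{low}), and hence the theorem. \hfill$\Box$

\vspace{3mm}

\noindent\emph{Proof of Corollary \ref{corgram}.} Write $A_{kl}=\ip{x_k}{x_l}$ and $B_{kl}=\ip{y_k}{y_l}$. The zero row sums imply that $\sum_kx_k=0$ and $\sum_ly_l=0$. The array $a(k,l)=\sqrt{n-1}\,x_k\otimes y_l$ is centred, and $|W|^2=(n-1)Q$. The covariance $(\sum_kx_kx_k^\intercal)\otimes(\sum_ly_ly_l^\intercal)$ has eigenvalues $\alpha_i\beta_j$, so $\Lambda_1=\tr(A^2)\tr(B^2)$. Also $\sum_k\E|a(k,\pi(k))|^4\leq n\sum_kA_{kk}^2\sum_lB_{ll}^2$. Now apply (\ref{main}). \hfill$\Box$

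\vspace{3mm}

\noindent\emph{Proof of Corollaries \ref{cortable} and \ref{corkw}.} For a table, let $A_{kl}=1/(np_i)-1/n$ if the individuals $k$ and $l$ both belong to row $i$, and $A_{kl}=-1/n$ if they belong to different rows. Then $A$ is an orthogonal projection of rank $I-1$ with zero row sums, and $\sum_kA_{kk}^2\leq\sum_i(np_i)^{-1}$. Define $B$ from the columns in the same way. In the previous proof, $Q=X^2/n$, the covariance is a projection of rank $\nu$, and
\[
L\leq\frac1\nu\sum_{i,j}\frac1{e_{ij}}=\frac{IJ}{\nu H}\leq\frac4H.
\]
Theorem \ref{thm1} gives the stated bounds for $(n-1)X^2/n$. The $\chi^2_{(\nu)}$ density $f_\nu$ satisfies $xf_\nu(x)\leq C\sqrt\nu$. Removing the factor $(n-1)/n$ therefore costs at most $C\sqrt\nu/n$, which is at most $C/H$ because $H\leq n/(IJ)$.

For Corollary \ref{corkw}, define $A$ from the groups in the same way. Take $B=yy^\intercal$, where $y$ is the data vector, centred and scaled to have norm $1$. Then $Q=\mathrm{SSB}/\mathrm{SST}$ and $\sum_kB_{kk}^2=\kappa/n$. Apply Corollary \ref{corgram} with $\rho=1/5$. \hfill$\Box$

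\vspace{3mm}

\noindent\emph{Proof of Corollary \ref{corpd}.} Constants may now depend on $\lambda$. Drop the subscripts of a cell, and put $y=(U-e)/e$ and $z=\sqrt e\,y$. Then $\Xi=T_\lambda-X^2$ is the sum over cells of $e\,g(y)$, where
\[
g(y)=\frac{2\{(1+y)^{\lambda+1}-1-(\lambda+1)y\}}{\lambda(\lambda+1)}-y^2,
\]
with the usual limit at $\lambda=0$. This function is continuous on $[-1,\infty)$ and has polynomial growth. So for some $m$ and $c_5$ depending on $\lambda$,
\[
g(y)=\frac{\lambda-1}3y^3+\frac{(\lambda-1)(\lambda-2)}{12}y^4+c_5y^5+O\big(y^6(1+|y|)^m\big).
\]
The count $U$ is hypergeometric, and so has the law of a sum of independent Bernoulli variables \cite{vm82}. Its cumulants are therefore $O(e)$. As $e\geq1$, all moments of $z$ are bounded, $\E(U-e)^5=O(e^2)$, and
\begin{align*}
\E(U-e)^3&=e(1-p)(1-2p)(1-q)(1-2q)+O(1),\\
\E(U-e)^4&=3e^2(1-p)^2(1-q)^2+O(e).
\end{align*}
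Summing over cells gives (\ref{bias}).

Increasing $U$ by one changes $e\,g(y)$ by at most $C(1+|z|)^m/e$, after enlarging $m$. For $y\geq-1/2$ this follows from $|g'(y)|\leq Cy^2(1+|y|)^{m-2}$. For $y<-1/2$ the change is at most $Ce\leq Cz^4/e$. The same bound then holds for a decrease by one. The spectral gap for random transpositions \cite{ds81} gives
\[
\mathrm{Var}(\Xi)\leq\frac1{4n}\sum_{k,l=1}^n\E\big\{\Xi(\pi\circ(k\,l))-\Xi(\pi)\big\}^2.
\]
A transposition changes at most four counts, each by one. A given cell is affected by at most $2n(U+e)$ ordered pairs $(k,l)$. Hence $\mathrm{Var}(\Xi)\leq C\sum_{i,j}e_{ij}^{-1}\leq C\nu/H$. Since $f_\nu\leq C/\sqrt\nu$, Corollary \ref{cortable} and Chebyshev's inequality give, for any $x>0$,
\[
\dK(T_\lambda-b_\lambda,\chi^2_{(\nu)})\leq C\bigg(\frac1H+\frac x{\sqrt\nu}+\frac\nu{Hx^2}\bigg).
\]
Take $x=\sqrt\nu\,H^{-1/3}$. \hfill$\Box$

\vspace{3mm}

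\noindent\emph{Proof of Corollary \ref{corind}.} Suppose first that each $\xi_i$ is uniform on a finite list $x_1,\ldots,x_N$, $N\geq2$. Represent it by a stratum of size $N$ whose array has first row $(x_1,\ldots,x_N)$ and all other rows zero. Theorem \ref{thm1} then applies directly. In general, approximate the law of each $\xi_i$ by recentred empirical measures that converge weakly and in fourth moment. The covariance operators converge in trace norm, so the eigenvalue condition eventually holds with $\rho/2$, and the Gaussian laws converge. As $|G|^2$ has a continuous distribution, the bound passes to the limit. \hfill$\Box$

\appendix

\section{Geometry of numbers and proof of Lemma \ref{lemtheta}}\label{appa}

For a lattice $\Gamma\subset\R^{2s}$, let $\alpha(\Gamma)$ be the largest reciprocal covolume of a sublattice of $\Gamma$ of any rank, the zero lattice having covolume $1$. By Minkowski's second theorem, $\alpha(\Gamma)$ is comparable to the number of points of $\Gamma$ in the unit ball, with constants depending only on $s$. A ball of radius $1/2$ contains no more points of $\Gamma$ than the unit ball does, so $\sum_{v\in\Gamma}\ee^{-c|v|}\leq C\alpha(\Gamma)$. A bounded linear map with bounded inverse changes $\alpha$ by a bounded factor.

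Let $\mathrm{SL}_2(\R)$ act blockwise on $\R^s\times\R^s$, and let $k_\vartheta$ be the rotation through the angle $\vartheta$. We use the following theorem of G\"otze and Margulis, published in \cite{bghm} and also stated in \cite{gz14}. \emph{If $\beta s>2$, then for every $g\in\mathrm{SL}_2(\R)$ and every lattice $\Gamma\subset\R^{2s}$ of covolume $1$,}
\begin{equation}\label{gm}
\int_0^{2\pi}\alpha(gk_\vartheta\Gamma)^\beta\,\dd\vartheta\leq C_{s,\beta}\,\|g\|^{\beta s-2}\alpha(\Gamma)^\beta.
\end{equation}
By dilation, (\ref{gm}) extends to lattices whose covolume is bounded above and below.

\vspace{3mm}

\noindent\emph{Proof of Lemma \ref{lemtheta}.} Constants may depend on $A$ and $\beta$. Put $r=\sqrt M$ and $B_0=B/(2\pi)$. Fourier inversion, after an exponential tilt by $\pm1/r$, gives
\[
\PP(K_1'=k)\leq\frac{\ee^{-|k|/r}}{2\pi}\int_{-\pi}^\pi\ee^{M\{\cosh(1/r)\cos x-1\}}\,\dd x\leq\frac Cr\ee^{-|k|/r}.
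\]
Take the expectation over $K$ first, and use $1-\cos(2\pi x)\geq8\,\mathrm{dist}(x,\mathbb Z)^2$. We obtain
\begin{equation}\label{thal}
\theta_B(u)\leq\frac C{r^s}\sum_{m,k\in\mathbb Z^s}\exp\big(-8r^2|m-uB_0k|^2-|k|/r\big)\leq\frac C{r^s}\,\alpha(\Gamma_{r,u}),
\end{equation}
where
\[
\Gamma_{r,u}=\big\{\big(r(m-uB_0k),\,r^{-1}B_0k\big):m,k\in\mathbb Z^s\big\}.
\]
This lattice has covolume $|\det B_0|\asymp1$.

Let $u\leq A/r$. A point of $\Gamma_{r,u}$ in the unit ball has $|m|\leq1+A$. For each such $m$ there are at most $C\min\{r,1/(ur)\}^s$ choices of $k$. With (\ref{thal}), this proves the first claim.

Now let $1/(Ar)\leq u_0\leq2A$, and put $\Gamma=\Gamma_{1/u_0,u_0}$. A point of $\Gamma$ in the unit ball has $|m|\leq1+u_0$ and $|B_0k-m/u_0|\leq1$. Hence $\alpha(\Gamma)\leq C$. For $x\in[0,1]$,
\[
\Gamma_{r,u_0+u_0^2x}=g\,n_x\Gamma,\qquad g=\begin{pmatrix}ru_0&0\\0&(ru_0)^{-1}\end{pmatrix},\quad n_x=\begin{pmatrix}1&-x\\0&1\end{pmatrix}.
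\]
If $\vartheta=\arctan x$, then $n_xk_\vartheta^{-1}$ is bounded and lower triangular. Since $ru_0\geq1/A$, the matrix $g\,n_xk_\vartheta^{-1}g^{-1}\in\mathrm{SL}_2(\R)$ is also bounded. Thus $\alpha(gn_x\Gamma)\leq C\alpha(gk_\vartheta\Gamma)$. By (\ref{gm}) and (\ref{thal}),
\[
\int_{u_0}^{u_0+u_0^2}\theta_B(u)^\beta\,\dd u\leq Cu_0^2\,r^{-s\beta}(ru_0)^{s\beta-2}=\frac{Cu_0^{s\beta}}M.
\]
For $1/(Ar)\leq v\leq A$, the interval $[v,2v]$ is covered by at most $C/v$ intervals of this form with $u_0\in[v,2v]$. By H\"older's inequality,
\[
\int_v^{2v}\theta_B(u)^{1/2}\,\frac{\dd u}u\leq C\bigg(\frac{v^{s\beta-2}}M\bigg)^{1/(2\beta)}.
\]
As $s\beta>2$, summing over dyadic $v$ proves the second claim. \hfill$\Box$

\end{document}
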